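\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{definition}
\newtheorem{absatz}{}[section]
\theoremstyle{plain}
\newtheorem{thm}[absatz]{Theorem}
\newtheorem{prop}[absatz]{Proposition}
\newtheorem{lem}[absatz]{Lemma}
\newtheorem{cor}[absatz]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\overline{\mathcal L}}
\newcommand{\MM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
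\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\hyp}{\mu_{\rm hyp}}
\newcommand{\dif}{{\rm d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Arithmetic intersection numbers and the $L^4$-norm\\ of weight two forms on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a totally real field and $\phi$ a newform of weight two on the Shimura curve over $F$ attached to an Eichler order whose reduced discriminant has norm $N$. Our main theorem is the expected bound $\|\phi\|_4\ll N^{\eps}\|\phi\|_2$, uniformly in the level and in the quaternion algebra. The same bound holds for new eigenvectors of the Brandt matrices of definite algebras, provided that some prime divides the reduced discriminant exactly once. The proof uses no Fourier expansion of $\phi$. It combines the arithmetic Hodge index theorem with the Gross--Zagier formula. We deduce the bound $N^{1+\eps}$ for the admissible self-intersection number of the dualizing sheaf of a Shimura curve, and a Lindel\"of bound on average for triple product $L$-functions of Hilbert newforms of equal squarefree level.
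\end{abstract}

\section{Introduction}

The Arakelov invariants of a modular curve depend on the way the mass of its weight two cusp forms is distributed. A.~Abbes, P.~Michel and E.~Ullmo \cite{AU,MU} for $X_0(N)$, and H.~Mayer \cite{May} for $X_1(N)$, showed for suitable squarefree $N$ that the self-intersection number of the relative dualizing sheaf is asymptotic to $3g\log N$, where $g$ is the genus. Their main analytic input is the Rankin--Selberg transform, at a cusp, of the average of $y^2|f|^2$ over an orthonormal basis of cusp forms $f$.

In this article we argue in the opposite direction. We show that an arithmetic intersection number controls the mass distribution of a \emph{single} form, and we bound this number without using a cusp. This solves the $L^4$-norm problem in the level aspect for weight two newforms on Shimura curves.

The problem is to show that a newform of level $N$ and $L^2$-norm one, on a surface with total measure one, has $L^4$-norm $O(N^\eps)$. Such a bound is known on average over the forms, by V.~Blomer \cite{Blo} for $\Gamma_0(N)$ and by I.~Khayutin, P.~Nelson and R.~Steiner \cite{KNS} for compact quotients over $\QQ$. For an individual form on $\Gamma_0(N)$, with $N$ prime and the weight large in terms of $\eps$, the work of J.~Buttcane and R.~Khan \cite{BK} gives $O(N^{1/12+\eps})$ (cf.~\cite{KNS}, section 1.1). M.~Fischer \cite{Fis} treats the depth aspect $N=p^r$. Compact quotients have no Fourier expansions. There, interpolation with the sup-norm bound of \cite{KNS} gives $O(N^{1/8+\eps})$ over $\QQ$ in squarefree level. For sup-norms on definite algebras over totally real fields see \cite{BM}.

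\begin{absatz}{\it Quaternionic newforms.}\label{abs:forms}
Fix a totally real field $F$ of degree $n$ with ring of integers $\OO$. We write $|\fa|$ for the absolute norm of an ideal. Let $\fd,\fm$ be coprime ideals of $\OO$, with $\fd$ a product of $r\ge0$ distinct primes, and put
\[
\fn=\fd\fm,\qquad N=|\fn|.
\]
We call the pair $(\fd,\fm)$ \emph{indefinite} if $n+r$ is odd, and \emph{definite} otherwise. Let $B$ be the quaternion algebra over $F$ which ramifies exactly at the primes dividing $\fd$ and at the real places, except for one real place $\tau$ in the indefinite case. Let $R\subset B$ be an Eichler order of level $\fm$, and put $U=\widehat F^\times\widehat R^\times$.

In the indefinite case we have the Shimura curve $X=X(\fd,\fm)$ over $F$, with
\[
X_\tau(\CC)=B^\times\backslash\big(\HH^\pm\times\widehat B^\times/U\big)\cup\{\text{cusps}\}.
\]
Cusps occur only for $B=M_2(\QQ)$, where $X=X_0(N)$. A \emph{newform} is a holomorphic differential $\phi=f(z)\dif z\neq0$ on $X_\tau(\CC)$ having the Hecke eigenvalues of a Hilbert newform of parallel weight two, trivial character and conductor $\fn$. We put $|\phi|=y|f(z)|$ and use the hyperbolic measure.

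In the definite case we have the finite set $S=B^\times\backslash\widehat B^\times/U$. We give the class of $s$ the measure $1/w_s$, where $w_s$ is the order of $(B^\times\cap sUs^{-1})/F^\times$. A \emph{newform} is a non-zero function $\phi:S\to\RR$ having the Hecke eigenvalues of such a Hilbert newform.

In both cases $\|\phi\|_p$ denotes the $L^p$-norm of $|\phi|$ for the measure rescaled to total mass one.
\end{absatz}

\begin{absatz}{\it Main results.}
Our main theorem (cf.~theorem \ref{thm:main}) reads as follows.

\begin{theorem*}
Let $\phi$ be a newform for $(\fd,\fm)$. In the definite case assume that some prime divides $\fn$ exactly once. Then, for every $\eps>0$,
\[
\|\phi\|_4\ll_{F,\eps}N^\eps\|\phi\|_2 .
\]
\end{theorem*}

Since $\|\phi\|_4\ge\|\phi\|_2$, the exponent is optimal. The level $\fm$ need not be squarefree. The proof also bounds the invariant studied in \cite{AU,MU,May}, in its admissible version \cite{Zh93} (cf.~theorem \ref{thm:omega}).

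\begin{theorem*}
Every geometric component of $X(\fd,\fm)$ of genus at least two satisfies $\overline\omega_a^2\ll_{F,\eps}N^{1+\eps}$, and has infinitely many algebraic points of N\'eron--Tate height $O_{F,\eps}(N^\eps)$.
\end{theorem*}

The main theorem implies $\|\phi\|_\infty\ll N^{1/4+\eps}\|\phi\|_2$ (cf.~corollary \ref{cor:sup}). It also gives the following estimate (cf.~theorem \ref{thm:triple}).

\begin{theorem*}
Let $\fn$ be squarefree. Let $\pi_1,\pi_2$ be Hilbert newforms of parallel weight two, trivial character and conductor $\fn$, and let $\pi_3$ run through all such newforms. Then
\[
\sum_{\pi_3}L\big(\tfrac12,\pi_1\times\pi_2\times\pi_3\big)\ll_{F,\eps}N^{1+\eps}.
\]
\end{theorem*}

The terms are non-negative, and the convexity bound for a single one of them is $N^{5/4+\eps}$. Our method needs the abelian variety attached to $\phi$, and it proves nothing for higher weights or for Maass forms. The constants are ineffective, because we use the Brauer--Siegel theorem.
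\end{absatz}

\begin{absatz}{\it Outline.}
A newform $\phi$ defines a summand $h_\phi$ of the N\'eron--Tate height on $X$. For a large finite set $Y$ of algebraic points, the Hodge index theorem gives an inequality of the shape
\begin{equation}\label{eq:shape}
\sum_{\text{places}}\text{energy of }(\mu_\phi-\sigma_Y)\ \ll\ \frac1{\#Y}\sum_{y\in Y}h_\phi(y)+\text{error terms}.
\end{equation}
Here $\sigma_Y$ is a smoothed counting measure. At a real place, $\mu_\phi$ is the probability measure proportional to $|\phi|^2$. At a place of multiplicative reduction it is given by the square of a Brandt eigenvector. We take for $Y$ a family of CM points. They are equidistributed for the hyperbolic measure, and by the Gross--Zagier formula their mean height $h_\phi$ is $O(N^{-1+\eps})$. Hence $\mu_\phi$ is close to the hyperbolic measure in energy. As $\phi$ is holomorphic, this is enough to bound $\|\phi\|_4$.

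Section 2 collects background material, and section 3 proves \eqref{eq:shape}. This is a quantitative form of the equidistribution theorem of L.~Szpiro, E.~Ullmo and S.~Zhang \cite{SUZ}, in the spirit of \cite{BP,FRL}. For our purpose the genus must not enter the main term. Section 4 constructs the CM points. Section 5 bounds their mean height by averaging over the CM field, an idea used by G.~Ricotta and N.~Templier \cite{RT} for elliptic curves over $\QQ$. Sections 6 and 7 treat the real and the finite places in \eqref{eq:shape}, and section 8 contains the applications. The appendix proves an estimate for sums of Hecke eigenvalues.
\end{absatz}

\section{Background material}

\begin{absatz}{\it Conventions.}
Implied constants depend only on $F$ and $\eps$. The letter $C$ denotes a constant depending only on $F$. Both $C$ and $\eps$ may change from line to line. For bounded $N$ there are only finitely many curves and, up to scalars, finitely many newforms. So we assume that $N$ is large. Until section 7 the pair $(\fd,\fm)$ is indefinite and $X=X(\fd,\fm)$. We write $\hyp=\dif x\,\dif y/y^2$, and $\rho$ for the hyperbolic distance. The norm $\|\cdot\|_{L^2}$ refers to $\hyp$ without rescaling.
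\end{absatz}

\begin{absatz}{\it Shimura curves.}\label{abs:shimura}
Our reference is \cite{YZZ}, chapter 3. The curve $X$ has $c\ll1$ geometric components, which $\Gal(\overline F/F)$ permutes transitively. The uniformization in \ref{abs:forms} holds at every real place $\tau$, with the corresponding algebra $B$. It is compatible with the Hecke correspondences $T_\fp$, $\fp\nmid\fn$, which are defined over $F$. Every component is the compactification of a quotient $\Gamma\backslash\HH$. All components have the same area $v=N^{1+o(1)}$ and the same genus $g$.

By \cite{GJ} and the Jacquet--Langlands correspondence, on the orthogonal complement of the locally constant functions in $L^2(X_\tau(\CC))$ we have
\begin{equation}\label{eq:gap}
\Delta\ge\tfrac3{16},\qquad \|T_\fp\|\le2|\fp|^{3/4},
\end{equation}
where $\Delta$ is the positive Laplacian. The first inequality implies $g\asymp v$ (see \cite{LMR}). In particular $g\ge2$.
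\end{absatz}

\begin{absatz}{\it Multiplicities.}\label{abs:beta}
Put $\beta(z)=\#\{\gamma\in\Gamma:\rho(z,\gamma z)\le2\}$. For $\gamma\in\Gamma$ the number $\tr(\gamma)^2/\mathrm{nr}(\gamma)$ lies in $\OO$, and its conjugates at the places other than $\tau$ lie in $[0,4]$. Hence elliptic elements have bounded order, and hyperbolic elements have translation length $\gg1$. By the Margulis lemma, $\beta(z)\ll1$ if there are no cusps.

On $X_0(N)$ we still have $\beta(z)\ll1$ outside the cusp neighbourhoods bounded by horocycles of length one. Moreover $\beta(z)\ll\mathrm{Im}(z')$ everywhere, where $z'$ is the $\mathrm{SL}_2(\ZZ)$-reduced point equivalent to $z$.
\end{absatz}

\begin{lem}\label{lem:local}
Let $f(z)\dif z$ be a holomorphic differential on a component of $X_\tau(\CC)$, and put $P=y^2|f|^2$. Assume $\int P\hyp=1$. Then
\[
\|\nabla P\|_{L^2}\ll\|P\|_{L^2},\qquad \sup P\ll\|P\|_{L^2}\ll1 .
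\]
\end{lem}

\begin{proof}
Cauchy's estimates at $z=i$ and the homogeneity of $\HH$ give
\[
P(z)+|\nabla P(z)|\ll\int_{\rho(z,z')\le1}P(z')\hyp(z').
\]
Convolution with an integrable radial kernel is bounded on $L^2(\Gamma\backslash\HH)$ by the $L^1$-norm of the kernel. This proves the first claim. The Cauchy--Schwarz inequality gives $P(z)\ll\beta(z)^{1/2}\|P\|_{L^2}$. In a cusp neighbourhood as in \ref{abs:beta}, the maximum principle for $f/q$ bounds $P$ by its values on the boundary horocycle. Hence $\sup P\ll\|P\|_{L^2}$. Finally, $\|P\|^2_{L^2}\le\sup P$.
\end{proof}

\begin{absatz}{\it The height attached to a newform.}\label{abs:idem}
Let $J$ be the Jacobian of $X$. Over $\overline F$ it is the product of the Jacobians of the components. Let $\langle\cdot,\cdot\rangle$ be the absolute N\'eron--Tate pairing, normalized so that $\|\cdot\|^2$ is the canonical height for twice a theta divisor. Let $\xi$ be the Hodge class, normalized to have degree one on each component. A point $x$ defines an element $x-\xi$ of $J(\overline F)\otimes\QQ$, where $\xi$ is taken on the component of $x$. This construction commutes with Hecke operators and degeneracy maps.

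Let $\pi$ be a Hilbert newform of parallel weight two, trivial character and conductor $\fn'$, where $\fd\mid\fn'\mid\fn$. The real algebra generated by the $T_\fp$ contains the orthogonal projector $e_\pi\in\End(J)\otimes\RR$ onto the $\pi$-isotypic part, and the $e_\pi$ add up to the identity. We put
\[
h_\pi(x)=\|e_\pi(x-\xi)\|^2 .
\]

Now let $\fn'=\fn$. By multiplicity one, $e_\pi$ acts on the differentials of $X_\tau(\CC)$ as the projector onto a newform $\phi$. Let $Z$ be a geometric component. Let $t_\pi\in\End(\Jac Z)\otimes\RR$ be the inclusion into $J$, followed by $e_\pi$ and by the projection to $\Jac Z$. It is symmetric and positive semidefinite. Its trace on differentials does not depend on $Z$, because the Hecke operators are defined over $F$. So this trace is $1/c$. Therefore $\phi$ has the same $L^2$-mass on every component, and $t_\pi$ acts on differentials as $1/c$ times the projector onto $\phi|_Z$.
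\end{absatz}

\section{Energy and small points}

In this section $Z$ is any smooth projective connected curve of genus $g\ge2$ over $\overline\QQ$, and $\xi$ is a rational divisor class of degree one on $Z$. Implied constants are absolute.

\begin{absatz}{\it The Hodge index theorem.}
Let $k$ be a number field over which all objects under consideration are defined and $Z$ has semistable reduction. We use line bundles with adelic metrics \cite{Zh93,Zh95}, and we divide all intersection numbers by $[k:\QQ]$.

Let $w$ be a complex embedding or a finite place of $k$. In the first case let $Z_w$ be the Riemann surface. In the second case let $Z_w$ be the dual graph of the minimal regular model, where each edge has length $\log\#k(w)$. A signed measure $\mu$ of mass zero on $Z_w$ has a potential $u$, defined by $\dif\dif^cu=-\mu$. Here $\dif\dif^c\log|z|=\delta_0$ on a surface, and $\dif\dif^c$ is the second derivative on a graph. The \emph{energy} of $\mu$ is $\EE_w(\mu)=\int u\,\mu$. It equals $\frac1{2\pi}\int|\nabla u|^2$ on a surface and $\int(u')^2$ on a graph. For a family $\mu=(\mu_w)$ we put
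\[
\EE(\mu)=\frac1{[k:\QQ]}\sum_w\EE_w(\mu_w),
\]
and we write $\EE_\infty(\mu)$ for the contribution of the embeddings.

Let $\overline{\mathcal N}$ be an integrable adelic line bundle of degree zero whose curvature is supported on the $Z_w$. It differs from the flat one by the potentials of its curvature. So the theorem of G.~Faltings and P.~Hriljac (\cite{Fal}, theorem 4; \cite{Zh93}, section 5) gives
\begin{equation}\label{eq:hodge}
\overline{\mathcal N}^2=-\|\mathcal N\|^2-\EE\big(c_1(\overline{\mathcal N})\big).
\end{equation}
This extends to real coefficients by bilinearity.
\end{absatz}

\begin{absatz}{\it Canonical metrics.}\label{abs:canonical}
Let $t\neq0$ in $\End(\Jac Z)\otimes\RR$ be symmetric and positive semidefinite, and let $\tr t$ be its trace on differentials. The quadratic form $\langle t\,\cdot,\cdot\rangle$ is the height function of a symmetric nef $\RR$-line bundle on $\Jac Z$ with its canonical metrics. Pull this bundle back by $x\mapsto x-\xi$ and divide it by its degree $2\tr t$. We obtain an adelic $\RR$-line bundle $\LL_t$ of degree one on $Z$, with height function
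\[
\frac{h_t(x)}{2\tr t},\qquad h_t(x):=\langle t(x-\xi),x-\xi\rangle .
\]
Canonical heights of subvarieties are non-negative \cite{Zh95}, and $t$ is a limit of rational positive definite elements. Hence $\LL_t^2\ge0$.

The curvature $\mu_t$ of $\LL_t$ is a probability measure on each $Z_w$. At an embedding,
\[
\mu_t=\frac1{\tr t}\sum_jt_j\,\frac i2\,\omega_j\wedge\overline\omega_j,
\]
where the $\omega_j$ form an orthonormal basis of differentials with $t\omega_j=t_j\omega_j$. At a finite place, the restriction of $\mu_t$ to the open edges is
\begin{equation}\label{eq:graphmeasure}
\frac1{\tr t}\sum_jt_j\Big(\frac{\omega_j}{\dif x}\Big)^2\dif x,
\end{equation}
where now the $\omega_j$ form an orthonormal eigenbasis of the harmonic forms on the graph. Indeed, on the Raynaud uniformization the canonical metric differs from a model metric by a quadratic function of the tropical coordinates \cite{Gub}, and on each edge these coordinates are the integrals of the $\omega_j$ \cite{BR}.
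\end{absatz}

\begin{absatz}{\it Two known inequalities.}
Let $\overline\omega_a$ be the admissible dualizing sheaf and $K_Z$ the canonical class. The class underlying $\LL_1$ is $\mathcal L_1=(K_Z+2\xi)/2g$. By Zhang's formula (see \cite{dJ}, (1.3)),
\begin{equation}\label{eq:zhang}
4g^2\LL_1^2=\frac g{g-1}\,\overline\omega_a^2+4(g-1)\Big\|\xi-\frac{K_Z}{2g-2}\Big\|^2 .
\end{equation}
Let $\delta$ be the total length of all the graphs $Z_w$, divided by $[k:\QQ]$. Let $\varphi$ be the sum of the local invariants of \cite{Zh10}, normalized in the same way. Z.~Cinkir \cite{Cin} proved $\delta\ll\varphi$, and R.~de Jong (\cite{dJ}, corollary 1.4) proved $\varphi\le\frac{3g-1}2\overline\omega_a^2$. Together with \eqref{eq:zhang} this gives
\begin{equation}\label{eq:delta}
\delta+\|\xi-\mathcal L_1\|^2\ll g^3\LL_1^2 .
\end{equation}
\end{absatz}

\begin{absatz}{\it Metrized points.}\label{abs:points}
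For $y\in Z(k)$ let $\overline y$ be the line bundle $\OO(y)$ with the following metrics. At a finite place we use the section through $y$ on the minimal regular model. The Green function is then non-negative and vanishes on $Z_w$. The curvature $\sigma_y$ is the Dirac measure at the component to which $y$ reduces. At an embedding we choose any Green function $g_y\ge0$ for $y$ such that $\sigma_y=\dif\dif^cg_y+\delta_y$ is a probability measure with continuous potential. Then
\begin{equation}\label{eq:points}
\overline y\cdot\overline y'\ge0\quad(y\ne y'),\qquad
\LL_t\cdot\overline y=\frac{h_t(y)}{2\tr t}+\frac1{[k:\QQ]}\sum_{w\mid\infty}\int_{Z_w}g_y\,\mu_t\ \ge0 .
\end{equation}
For a set $Y$ of $M$ distinct points, let $\sigma_Y$, $I_t$ and $D$ be the averages over $y\in Y$ of
\[
\sigma_y,\qquad \LL_t\cdot\overline y,\qquad h_1(y)+\EE_\infty(\sigma_y-\mu_1),
\]
respectively.
\end{absatz}

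\begin{prop}\label{prop:energy}
There is an absolute constant $C_0$ such that, if $M\ge C_0g^3$, then for every $t$ as above
\[
\LL_t^2+\EE(\mu_t-\sigma_Y)\le2I_t+O\Big(\frac{D+g^3I_1}M\Big).
\]
\end{prop}

\begin{proof}
Let $\overline Y$ be the average of the $\overline y$. Formula \eqref{eq:hodge} for $\LL_t-\overline Y$ gives
\begin{equation}\label{eq:first}
\LL_t^2+\EE(\mu_t-\sigma_Y)\le2I_t-\overline Y^2 .
\end{equation}
The same formula for $\overline y-\LL_1$ gives
\[
-\overline y^2=\LL_1^2-2\,\LL_1\cdot\overline y+\|y-\mathcal L_1\|^2+\EE(\sigma_y-\mu_1).
\]
On a graph, the potential of a difference of two probability measures has slope at most one. So the finite places contribute at most $\delta$ to the last term. By \eqref{eq:delta},
\[
-\overline y^2\le2h_1(y)+\EE_\infty(\sigma_y-\mu_1)+O\big(g^3\LL_1^2\big).
\]
The mixed terms in $\overline Y^2$ are non-negative by \eqref{eq:points}. Therefore
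\begin{equation}\label{eq:second}
-\overline Y^2\le\frac{2D+O\big(g^3\LL_1^2\big)}M .
\end{equation}
Insert this into \eqref{eq:first} with $t=1$. If $C_0$ is large enough, we obtain $\LL_1^2\le4I_1+4D/M$. Substituting this bound into \eqref{eq:second} and using \eqref{eq:first} again proves the proposition.
\end{proof}

\section{CM points and the Gross--Zagier formula}

We return to the Shimura curve $X$ and construct the set of points to which proposition \ref{prop:energy} will be applied. For $m\in F$ we write $m^{(1)},\dots,m^{(n)}$ for its real conjugates and $|m|$ for the norm of $m\OO$.

\begin{absatz}{\it A family of CM fields.}\label{abs:family}
Choose a prime $\fp$ with $N^4\le|\fp|\le2N^4$, and put $\ff=8\fn\fp$. Choose $m_0\in\OO$ prime to $\ff$ such that the primes dividing $\fd\fp$ are inert in $F(\sqrt{-m_0})$ and the other primes dividing $\ff$ are split. These conditions depend only on $m_0$ modulo $\ff$. Put
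\[
Q=T^n=N^{A},
\]
where $A$ is a large constant depending only on $F$. The constants $C$ below do not depend on $A$. Let $\MM$ be the set of $m\equiv m_0\bmod\ff$ such that $m\OO$ is squarefree and $T<m^{(i)}\le2T$ for all $i$. An ideal $\fr^2$ has $O(Q/|\fr|^2)$ non-zero elements in the cube $[0,3T]^n$. So the usual sieve for squarefree elements gives $\#\MM\asymp Q/|\ff|$, if $A$ is large enough.

The CM field $K_m=F(\sqrt{-m})$ has relative discriminant $m\OO$. Distinct elements of $\MM$ give distinct fields. Indeed, otherwise their ratio would be a unit $u\neq1$ with all conjugates in $(\frac12,2)$, and $u-1$ would have norm less than one. We also have
\begin{equation}\label{eq:units}
K_m^\times\cap\widehat F^\times\widehat\OO_{K_m}^\times=F^\times .
\end{equation}
For if $\alpha$ lies in the left side, then $\alpha/\overline\alpha$ is a root of unity, hence $\pm1$ as $T$ is large. The value $-1$ is impossible because $m\OO$ is not a square.

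For $\fc\in\{\OO,\fp\}$ put $\OO_\fc=\OO+\fc\OO_{K_m}$ and $G_\fc=\widehat K_m^\times/K_m^\times\widehat F^\times\widehat\OO_\fc^\times$. By \eqref{eq:units} and the Brauer--Siegel theorem,
\begin{equation}\label{eq:classno}
\#G_\OO=Q^{1/2+o(1)},\qquad \#G_\fp=(|\fp|+1)\,\#G_\OO .
\end{equation}
\end{absatz}

\begin{absatz}{\it The set of points.}\label{abs:Y}
By the splitting conditions, $X$ has a CM point with order $\OO_{K_m}$. Choose one for each $m\in\MM$, and let $Y_0$ be the union of their $\Gal(\overline F/F)$-orbits. By Shimura's reciprocity law, the conjugates over $K_m$ of a point with order $\OO_\fc$ form a $G_\fc$-torsor. As $\fp$ is inert, $T_\fp$ maps a $G_\OO$-torsor to a $G_\fp$-torsor, with all multiplicities equal to one. A point with order $\OO_\fp$ has only one $T_\fp$-neighbour with maximal order. Hence
\[
Y_1:=T_\fp Y_0
\]
is a set of distinct points. It is stable under $\Gal(\overline F/F)$, and it contains no elliptic point. For $A$ large enough, each component of $X$ contains $\#Y_1/c\ge Q$ of its points.
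\end{absatz}

\begin{absatz}{\it The Gross--Zagier formula.}
Let $\pi$ have conductor $\fn$. Let $x$ be a CM point with order $\OO_\fc\subset K_m$, and let $\chi$ be a character of $G_\fc$ of conductor $\fc$. The formula of B.~Gross and D.~Zagier \cite{GZ}, extended to Shimura curves in \cite{YZZ}, is made explicit in \cite{CST}, theorem 1.5, special case 1. Since $\fn$ is prime to $m\fc$, it gives
\begin{equation}\label{eq:GZ}
\Big\|\sum_{s\in G_\fc}\chi(s)\,e_\pi(x^s-\xi)\Big\|^2\asymp\frac{|m|^{1/2}|\fc|}{(f_\pi,f_\pi)}\,L'\big(\tfrac12,\pi\times\chi\big).
\end{equation}
Here $(f_\pi,f_\pi)$ is the Petersson norm of the normalized Hilbert newform for the hyperbolic measure. (The curve in \cite{CST} is a cover of $X$ of degree at most the class number of $F$, which affects only the implied constants.) In particular $L'(\frac12,\pi\times\chi)\ge0$. By the Rankin--Selberg formula and the estimate $L(1,\mathrm{ad}\,\pi)=N^{o(1)}$ (see \cite{HL}, and \cite{BH} over $F$), we have $(f_\pi,f_\pi)=N^{1+o(1)}$.

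For any $\pi$ as in \ref{abs:idem} we define
\[
A_m(\pi)=\frac1{\#G_\fp}\sum_{\chi}L'\big(\tfrac12,\pi\times\chi\big).
\]
The sum is over all characters of $G_\fp$, and each $L$-function is the primitive one.
\end{absatz}

\begin{lem}\label{lem:height}
Let $\pi$ have conductor $\fn'$ with $\fd\mid\fn'\mid\fn$, and let $y\in X(\overline F)$ be a CM point with order $\OO_\fp\subset K_m$. Then
\[
h_\pi(y)\ll N^{-1+\eps}A_m(\pi).
\]
\end{lem}

\begin{proof}
First let $\fn'=\fn$. Heights are Galois invariant, so Parseval's identity gives
\[
h_\pi(y)=\frac1{(\#G_\fp)^2}\sum_\chi\Big\|\sum_{s\in G_\fp}\chi(s)\,e_\pi(y^s-\xi)\Big\|^2 .
\]
If $\chi$ has conductor $\fp$, we apply \eqref{eq:GZ}. If $\chi$ has conductor $\OO$, the inner sum is the image under $T_\fp$ of the corresponding sum for a point with maximal order. We then apply \eqref{eq:GZ} and the bound $2|\fp|^{1/2}$ for the eigenvalue of $T_\fp$. In both cases the square of the norm is $\ll Q^{1/2}|\fp|N^{-1+\eps}L'(\frac12,\pi\times\chi)$. Now \eqref{eq:classno} gives the claim.

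In general put $X'=X(\fd,\fn'/\fd)$ and $N'=|\fn'|$. For $\fa\mid\fn/\fn'$ there is a degeneracy map $\alpha_\fa:X\to X'$. These maps have a common degree $d\ge N/N'$. The $\pi$-part of $J$ is spanned by the pull-backs of the $\pi$-part of $\Jac X'$. On the latter, $\alpha_{\fa*}\alpha_{\fa'}^*$ is multiplication by $d\,\mathsf G_{\fa\fa'}$. The matrix $\mathsf G$ is the tensor product, over the primes $\fq\mid\fn/\fn'$, of the Gram matrices of the translates of a unit newvector of $\pi_\fq$ by powers of $\mathrm{diag}(\varpi_\fq^{-1},1)$.

In the Kirillov model, each local factor is a Toeplitz matrix whose symbol is $|L(\frac12+iu,\pi_\fq)|^2$ divided by its mean. This symbol is bounded below by an absolute constant. So all eigenvalues of $\mathsf G$ are $\gg N^{-\eps}$, and
\[
h_\pi(y)\ll\frac{N^\eps}d\sum_\fa h_\pi(\alpha_\fa y),
\]
where the heights on the right are taken on $X'$. Each $\alpha_\fa y$ is a CM point with order $\OO_\fp$. The first part of the proof, applied on $X'$, bounds its height by $N^\eps A_m(\pi)/N'$. This proves the lemma.
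\end{proof}

\section{Contribution of the Rankin--Selberg $L$-functions}

In this section we bound the mean of $A_m(\pi)$. We may take $Q$ to be as large a power of $N$ as we like. So any power saving in $Q$ is enough, provided that the dependence on $N$ is polynomial.

\begin{prop}\label{prop:moment}
If $A$ is large enough, then for every $\pi$ of conductor $\fn'$ with $\fd\mid\fn'\mid\fn$ we have
\[
\sum_{m\in\MM}A_m(\pi)\ll N^\eps\,\#\MM .
\]
\end{prop}

\begin{proof}
Fix a smooth function $\psi\ge0$ on $\RR^n$ which is supported in $[\frac12,3]^n$ and equals $1$ on $[1,2]^n$. Formulas \eqref{eq:units} and \eqref{eq:GZ} hold in this larger range of $m/T$ as well. Since $A_m(\pi)\ge0$, it suffices to bound $\sum\psi(m/T)A_m(\pi)$, summed over the $m\equiv m_0\bmod\ff$ with $m\OO$ squarefree.

\emph{The approximate functional equation.} Let $\lambda(\fa)\ll|\fa|^\eps$ be the normalized Hecke eigenvalues of $\pi$. We put $\lambda(\fa)=0$ if $\fa$ is not integral. Let $\eta_m$ be the quadratic character of $K_m/F$. For $\chi$ of conductor $\fc$,
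\[
L(s,\pi\times\chi)=\sum_{(\fe,\fn'\fc)=1}\frac{\eta_m(\fe)}{|\fe|^{2s}}\sum_{(\fA,\fc)=1}\frac{\lambda(\mathrm N\fA)\chi(\fA)}{|\fA|^s},
\]
where $\fA$ runs through ideals of $\OO_{K_m}$ and $\mathrm N$ is the norm to $F$. The product of this function with $(d_F^2|m\fn'\fc^2|)^s\,\Gamma_\CC(s+\frac12)^{2n}$ is entire, and it changes sign under $s\mapsto1-s$. Here $d_F$ is the discriminant of $F$. A shift of contour therefore gives
\begin{equation}\label{eq:afe}
A_m(\pi)=2\sum_{\fc\mid\fp}\ \sum_{(\fe,\fn'\fc)=1}\frac{\eta_m(\fe)}{|\fe|}\sum_{\fA}\kappa_\fc(\fA)\frac{\lambda(\mathrm N\fA)}{|\fA|^{1/2}}\,W\Big(\frac{|\fe|^2|\fA|}{d_F^2|m\fn'\fc^2|}\Big),
\end{equation}
where
\[
W(u)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(1+s)^{2n}}{(2\pi)^{2ns}}\,u^{-s}\frac{\dif s}{s^2},\qquad
\kappa_\fc(\fA)=\frac1{\#G_\fp}\sum_{\mathrm{cond}\,\chi=\fc}\chi(\fA),
\]
and $\kappa_\fc(\fA)=0$ unless $\fA$ is prime to $\fc$. For all $j,l\ge0$ we have
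\[
u^jW^{(j)}(u)\ll_{j,l}(1+|\log u|)(1+u)^{-l}.
\]

\emph{The ideals which occur.} We have $|\kappa_\fc|\le1$, and $\kappa_\fc(\fA)=0$ unless $\fA$ is trivial in $G_\OO$. Fix integral representatives $\fb$ of the ideal classes of $F$. They are prime to $\fp$, as $N$ is large. The ideals which occur are
\[
\fA=\alpha\fb^{-1},\qquad \alpha=\frac{a+b\sqrt{-m}}2,\qquad a\in\fb,\quad b\in\OO,\quad \nu:=\frac{a^2+b^2m}4\in\fb^2 .
\]
By \eqref{eq:units}, $\fA$ determines $\fb$, and it determines $\alpha$ up to $\OO^\times$. The ideal $\fA$ is prime to $\fp$ unless $a,b\in\fp$. If it is prime to $\fp$, it is trivial in $G_\fp$ exactly when $b\in\fp$. Thus $\kappa_\fc(\fA)$ depends on $a$ and $b$ but not on $m$. The condition $\nu\in\fb^2$ is taken care of by our convention on $\lambda$.

\emph{The terms with $b=0$.} Here $\fA=\fa\OO_{K_m}$ for an ideal $\fa$ of $\OO$, and $|\fA|=|\fa|^2$. Estimated trivially, these terms contribute $O(N^\eps)$ to \eqref{eq:afe}. The number of $m$ is $O(\#\MM)$.

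\emph{The terms with $b\ne0$.} Multiplying by a unit, we arrange $|b^{(i)}|\asymp|b|^{1/n}$ for all $i$. Then $\nu^{(i)}\gg T$ for all $i$. Hence $|\nu|\gg|b|^2Q$, and $|\nu|\gg Q\,(a^{(i)})^2/T$ for each $i$. We have $|\fn'\fc^2|\ll N^9$, and $W$ decays rapidly. So, up to a negligible error, we may assume
\[
|\fe|\le N^{10},\qquad |b|\le N^{10},\qquad |a^{(i)}|\le N^{10}T^{1/2}.
\]
This leaves $O(N^CQ^{1/2})$ choices for $(\fc,\fe,\fb,a,b)$. Fix one of them. The sum over $m$ is a bounded multiple of
\[
\Sigma=\sum_{\substack{m\equiv m_0\bmod\ff\\ m\OO\text{ squarefree}}}\eta_m(\fe)\,\lambda(\nu\fb^{-2})\,|\nu|^{1/2}\,\Phi(\nu),
\]
where
\[
\Phi(\nu)=\frac{\psi(m/T)}{|\nu|}\,W\Big(\frac{|\fe|^2|\nu|}{d_F^2|m\fn'\fc^2\fb^2|}\Big).
\]
We regard $\Phi$ as a function of $\nu\in\RR^n$ by means of $m=(4\nu-a^2)/b^2$. It is supported in $(0,N^CT)^n$. Its derivatives of order $j$ are $O_j(N^\eps Q^{-1}T^{-j})$.

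The factor $\eta_m(\fe)$ is a constant times a quadratic residue symbol. So it extends to a bounded function of $m$ modulo $\fe$. We detect the squarefree condition by $\sum_{\fr^2\mid m}\mu(\fr)$. The ideals with $|\fr|>Q^{1/4}$ contribute, by the trivial estimate,
\[
\ll N^\eps Q^{-1/2}\sum_{|\fr|>Q^{1/4}}\frac Q{|\fr|^2}\ll N^\eps Q^{1/4}.
\]
For each of the $O(Q^{1/4})$ remaining $\fr$ and each residue of $m$ modulo $\fe$, the element $\nu\in\fb^2$ runs through a coset of a subgroup of finite index, or through the empty set. By lemma \ref{lem:wilton}, the sum over this coset is $O(N^C)$. Hence $\Sigma\ll N^CQ^{1/4}$.

Altogether the terms with $b\ne0$ contribute $O(N^CQ^{3/4})$. Since $\#\MM\gg QN^{-5}$, this is $O(\#\MM)$ for large $A$.
\end{proof}

From now on $A$ is fixed and sufficiently large.

\begin{cor}\label{cor:heights}
For every $\pi$ as in \ref{abs:idem}, the average of $h_\pi$ over $Y_1$ is $O(N^{-1+\eps})$. The average of $\|y-\xi\|^2$ over $Y_1$ is $O(N^\eps)$.
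\end{cor}

\begin{proof}
By \eqref{eq:classno}, each $m\in\MM$ accounts for a proportion $\ll N^\eps/\#\MM$ of $Y_1$. So the first claim follows from lemma \ref{lem:height} and proposition \ref{prop:moment}. The second follows by summing over $\pi$, for which there are at most $cg\ll N^{1+\eps}$ choices.
\end{proof}

\section{Analytic part}

Let $Z$ be a geometric component of $X$, and put $Y=Y_1\cap Z$ and $M=\#Y\ge Q$. By Galois invariance, corollary \ref{cor:heights} also holds for the averages over $Y$. We take $k\supset F$. For each embedding $w$ of $k$, the surface $Z_w$ is a component of some $X_\tau(\CC)$. Each of these $nc$ surfaces occurs equally often.

\begin{absatz}{\it Choice of the Green functions.}
Fix a radial kernel $k_0(z,z')\ge0$ on $\HH$, supported in $\rho(z,z')\le1$, such that
\[
\dif\dif^ck_0(\cdot,z')=k_1(\cdot,z')\hyp-\delta_{z'}
\]
with $k_1\ge0$ smooth. It is obtained by smoothing the Green function of a disc along the boundary. If $y\in X_\tau(\CC)$ is the image of a non-elliptic point $z'$, we put
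\[
g_y(z)=\sum_{\gamma\in\Gamma}k_0(z,\gamma z'),\qquad s_y(z)=\sum_{\gamma\in\Gamma}k_1(z,\gamma z')
\]
on the component of $y$, and zero on the other components. Then $g_y$ is a Green function as in \ref{abs:points}, with $\sigma_y=s_y\hyp$. Unfolding gives
\begin{equation}\label{eq:unfold}
\|g_y\|_{L^2}^2+\|s_y\|_{L^2}^2\ll\beta(z').
\end{equation}
Let $g_Y$ and $s_Y$ be the averages over $Y$.
\end{absatz}

\begin{lem}\label{lem:equi}
Put $c_0=\int_\HH k_0(z,i)\hyp(z)$. At every embedding $w$ we have
\[
\|g_Y-c_0/v\|_{L^2}+\|s_Y-1/v\|_{L^2}\ll N^{-1+\eps}.
\]
\end{lem}

\begin{proof}
On $X_\tau(\CC)$ put $\Psi_j=\frac c{\#Y_j}\sum_{y\in Y_j}g_y$ for $j=0,1$. Then $g_Y$ is the restriction of $\Psi_1$ to $Z_w$, and $\Psi_1=T_\fp\Psi_0/(|\fp|+1)$. All components contain equally many points of $Y_0$. So the projection of $\Psi_0$ to the locally constant functions is the constant $c_0/v$. By \eqref{eq:gap},
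\[
\|\Psi_1-c_0/v\|_{L^2}\le2|\fp|^{-1/4}\|\Psi_0\|_{L^2}\le2N^{-1}\|\Psi_0\|_{L^2}.
\]
By \eqref{eq:unfold}, it remains to see that the average of $\beta$ over $Y_0$ is $O(N^\eps)$. This is clear if there are no cusps. On $X_0(N)$ we have $\beta\ll m^{1/2}/a$ at a point lying over the reduced form $[a,b,\ast]$ of discriminant $-m$. There are $O(a^\eps)$ reduced forms with given $a$. So the sum of $\beta$ over a $G_\OO$-torsor is $O(Q^{1/2+\eps})$, and \eqref{eq:classno} applies. The proof for $s_Y$ is the same.
\end{proof}

\begin{thm}\label{thm:energy}
Let $t=1$, or let $t=t_\pi$ with $\pi$ of conductor $\fn$. Then
\[
\LL_t^2+\EE(\mu_t-\sigma_Y)\ll N^{-1+\eps}.
\]
The same bound holds for each of the two terms separately.
\end{thm}

\begin{proof}
At an embedding write $\mu_t=P_t\hyp$. The function $P_t$ is a convex combination of functions as in lemma \ref{lem:local}, so $\|P_t\|_{L^2}\ll1$. By lemma \ref{lem:equi},
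\[
\int g_Y\mu_t\le\frac{c_0}v+\|g_Y-c_0/v\|_{L^2}\|P_t\|_{L^2}\ll N^{-1+\eps}.
\]
For $t=t_\pi$ we have $\tr t=1/c$ and $h_t=h_\pi$ on $Z$. For $t=1$ we have $\tr t=g$. In both cases \eqref{eq:points} and corollary \ref{cor:heights} give $I_t\ll N^{-1+\eps}$.

For a function $u$ of mean zero, \eqref{eq:gap} gives
\begin{equation}\label{eq:Hminus}
\EE_w(u\hyp)=2\pi\int u\,\Delta^{-1}u\,\hyp\ll\|u\|_{L^2}^2 .
\end{equation}
Hence $\EE_w(\sigma_y-\mu_1)\ll\beta(y)\ll Q^{1/2}|\fp|$, by \eqref{eq:unfold} and \ref{abs:beta}. With corollary \ref{cor:heights} we get $D\ll Q^{1/2}N^4$. Since $M\ge Q=N^A$, proposition \ref{prop:energy} applies, and its error term is $O(1/N)$. The last claim holds because both terms are non-negative.
\end{proof}

\begin{prop}\label{prop:indef}
A newform $\phi$ for an indefinite pair satisfies $\|\phi\|_4\ll N^\eps\|\phi\|_2$.
\end{prop}

\begin{proof}
Let $\pi$ be the Hilbert newform attached to $\phi$. On a component of $X_\tau(\CC)$, let $P\hyp$ be the probability measure proportional to $|\phi|^2\hyp$. By \ref{abs:idem}, it equals $\mu_{t_\pi}$ at a proportion $1/nc$ of the embeddings $w$. All local energies are non-negative. So theorem \ref{thm:energy} gives $\EE_w((P-s_Y)\hyp)\ll N^{-1+\eps}$. Put $u=P-1/v$. By lemma \ref{lem:equi} and \eqref{eq:Hminus},
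\[
\EE_w(u\hyp)\ll N^{-1+\eps}.
\]
Now the Cauchy--Schwarz inequality and lemma \ref{lem:local} give
\[
\|P\|_{L^2}^2-\frac1v=\|u\|^2_{L^2}\le\|\Delta^{-1/2}u\|_{L^2}\,\|\nabla P\|_{L^2}\ll N^{-1/2+\eps}\|P\|_{L^2}.
\]
Hence $\|P\|^2_{L^2}\ll N^{-1+\eps}$. As $\phi$ has equal mass on all components, $\|\phi\|_4^4/\|\phi\|_2^4$ is the average over the components of $v\|P\|^2_{L^2}$. This is $O(N^\eps)$.
\end{proof}

\section{Geometric part and main theorem}

\begin{absatz}{\it The reduction graph.}\label{abs:graph}
Let $(\fd,\fm)$ be a definite pair with class set $S$, and let $\fq$ divide $\fn$ exactly once. Put
\[
X=X(\fd/\fq,\fm\fq)\ \text{ if }\fq\mid\fd,\qquad X=X(\fd\fq,\fm/\fq)\ \text{ if }\fq\mid\fm .
\]
The reduction of $X$ at $\fq$ is described by Deligne--Rapoport and Carayol in the first case, and by \v Cerednik--Drinfeld in the second. We refer to \cite{Rib} for $F=\QQ$, and to \cite{Car,Raj} in general. We need the following facts. They hold first for a sufficiently small level away from $\fq$, and then for $X$ by passing to a finite quotient.
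\begin{enumerate}
\item[(i)] Over $\overline F_\fq$ the curve $X$ has a semistable model with bipartite dual graph. The edges are in bijection with $S$, compatibly with the orientation and with the operators $T_\fp$, $\fp\nmid\fn$.
\item[(ii)] The node $s\in S$ has thickness $w_s$, for the valuation normalized on $F_\fq$.
\item[(iii)] A CM point reduces to a smooth point if $\fq$ splits in its field in the first case, and if $\fq$ is inert in its field in the second case.
\end{enumerate}
We attach to a function on $S$ the one-form on the graph which is constant on each edge and has the given integrals over the edges. This form is harmonic exactly when the function is orthogonal to all functions of the initial vertex and all functions of the terminal vertex. Such functions factor through the reduced norm in the first case, and are old at $\fq$ in the second. So a newform gives a harmonic form.
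\end{absatz}

\begin{prop}\label{prop:def}
In the situation of \ref{abs:graph}, a newform $\phi$ on $S$ satisfies $\|\phi\|_4\ll N^\eps\|\phi\|_2$.
\end{prop}

\begin{proof}
Let $\pi$ be the Hilbert newform attached to $\phi$. We apply theorem \ref{thm:energy} to $X$ and $t=t_\pi$. Assume $\|\phi\|_2=1$, and put $V=\sum_s1/w_s$. Eichler's mass formula gives $V\ll N^{1+\eps}$.

By multiplicity one, $e_\pi$ acts on the harmonic forms as the orthogonal projector onto $\phi$. On each component of the graph, $t_\pi$ is therefore a multiple of the projector onto the restriction of $\phi$. The factors add up to one. Each is at most $1/c$, because \eqref{eq:graphmeasure} has mass at most one. So each equals $1/c$. By \eqref{eq:graphmeasure}, $\mu_t$ is uniform on the edge $s$, with mass
\[
\mu(s)=\frac{c\,\phi(s)^2}{w_sV}.
\]
An edge with $\phi(s)\ne0$ lies on a cycle, so it belongs to the graph of the minimal model. By \ref{abs:family} and (iii), the measure $\sigma_Y$ has no mass in its interior. Hence the derivative of the potential of $\mu_t-\sigma_Y$ is affine on this edge, and it changes by $\mu(s)$ from one end to the other. If the edge has length $\ell$, it contributes at least $\mu(s)^2\ell/12$ to the energy.

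At a place $w\mid\fq$ of $k$ we have $\ell=[k_w:F_\fq]\,w_s\log|\fq|$. Counted with the weights $[k_w:F_\fq]$, the places $w\mid\fq$ give each component of $X$ over $\overline F_\fq$ exactly $[k:F]/c$ times. Therefore
\[
\EE(\mu_t-\sigma_Y)\ge\frac{\log|\fq|}{12nc}\sum_{s\in S}w_s\mu(s)^2=\frac{c\log|\fq|}{12nV}\,\|\phi\|_4^4 .
\]
The left side is $O(N^{-1+\eps})$ by theorem \ref{thm:energy}.
\end{proof}

\begin{thm}\label{thm:main}
Let $\phi$ be a newform for $(\fd,\fm)$. In the definite case assume that some prime divides $\fn$ exactly once. Then
\[
\|\phi\|_4\ll_{F,\eps}N^\eps\|\phi\|_2 .
\]
\end{thm}

\begin{proof}
Combine propositions \ref{prop:indef} and \ref{prop:def}.
\end{proof}

\section{Arithmetic applications}

\begin{absatz}{\it Admissible self-intersection number.}
For the modular curves considered in \cite{May}, the number $\overline\omega_a^2$ has order $g\log N$. Up to a factor $N^\eps$, the same upper bound holds for Shimura curves.
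\end{absatz}

\begin{thm}\label{thm:omega}
Let $Z$ be a geometric component of $X(\fd,\fm)$ of genus at least two. Then $\overline\omega_a^2\ll_{F,\eps}N^{1+\eps}$. Moreover, there are infinitely many $x\in Z(\overline\QQ)$ with $\|x-\xi\|^2\ll_{F,\eps}N^\eps$.
\end{thm}

\begin{proof}
Theorem \ref{thm:energy} gives $\LL_1^2\ll N^{-1+\eps}$, and \eqref{eq:zhang} gives $\overline\omega_a^2\le4g^2\LL_1^2$. By Zhang's inequality for successive minima \cite{Zh95}, the essential minimum of the height $\|x-\xi\|^2/2g$ is at most $\LL_1^2$.
\end{proof}

\begin{absatz}{\it Sup-norms.}
For $F=\QQ$ and squarefree $N$, the case $p=\infty$ of the next result is proved in \cite{KNS}, in all weights, by means of theta kernels.
\end{absatz}

\begin{cor}\label{cor:sup}
Under the assumptions of theorem \ref{thm:main}, we have for $4\le p\le\infty$
\[
\|\phi\|_p\ll_{F,\eps}N^{1/4-1/p+\eps}\|\phi\|_2 .
\]
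\end{cor}

\begin{proof}
In the indefinite case, lemma \ref{lem:local} gives $\|\phi\|_\infty^4\ll v\|\phi\|_4^4$. In the definite case the $w_s$ are bounded in terms of $F$, so $\|\phi\|^4_\infty\ll V\|\phi\|_4^4$. This proves the case $p=\infty$. The other cases follow by interpolation.
\end{proof}

\begin{absatz}{\it Triple products.}
Let $\fn\neq\OO$ be squarefree, and let $\pi_1,\pi_2,\pi_3$ be Hilbert newforms of parallel weight two, trivial character and conductor $\fn$. The local root numbers of $\pi_1\times\pi_2\times\pi_3$ are $-1$ at the real places and $+1$ at the primes not dividing $\fn$. Let $\fd$ be the product of the primes at which the local root number is $-1$.

If the pair $(\fd,\fn/\fd)$ is indefinite, the central value vanishes. If it is definite, let $\phi_1,\phi_2,\phi_3$ be the corresponding newforms on $S$, with $\|\phi_j\|_2=1$. The formula of A.~Ichino \cite{Ich}, which generalizes that of B.~Gross and S.~Kudla \cite{GK}, gives
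\begin{equation}\label{eq:ichino}
\Big(\int_S\phi_1\phi_2\phi_3\Big)^2=N^{-1+o(1)}\,L\big(\tfrac12,\pi_1\times\pi_2\times\pi_3\big)
\end{equation}
for the probability measure on $S$. Here we use $L(1,\mathrm{ad}\,\pi_j)=N^{o(1)}$, and the fact that the normalized local integral at $\fq\mid\fn$ is $\asymp|\fq|^{-1}$ (see \cite{II,Woo}).
\end{absatz}

\begin{thm}\label{thm:triple}
Let $\fn$ be squarefree, and let $\pi_1,\pi_2$ be as above. Then
\[
\sum_{\pi_3}L\big(\tfrac12,\pi_1\times\pi_2\times\pi_3\big)\ll_{F,\eps}N^{1+\eps}.
\]
In particular each term is $O(\mathcal C^{1/5+\eps})$, where $\mathcal C\asymp N^5$ is the conductor of the $L$-function.
\end{thm}

\begin{proof}
There are $O(N^\eps)$ divisors $\fd$ of $\fn$. Fix one, and consider the $\pi_3$ which lead to it. Bessel's inequality and theorem \ref{thm:main} give
\[
\sum_{\phi_3}\Big(\int_S\phi_1\phi_2\phi_3\Big)^2\le\|\phi_1\phi_2\|_2^2\le\|\phi_1\|_4^2\|\phi_2\|_4^2\ll N^\eps .
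\]
Now apply \eqref{eq:ichino}, which also shows that all terms are non-negative.
\end{proof}

\section{Appendix: Sums of Hecke eigenvalues}

We prove the form of Wilton's classical estimate which was used in proposition \ref{prop:moment}. Let $\pi$, $\lambda$ and $\fb$ be as in its proof.

\begin{lem}\label{lem:wilton}
Let $H\ge T\ge1$. Let $\Phi$ be a smooth function supported in $(0,H)^n$, whose derivatives of order $j$ are bounded by $T^{-j}$ for $0\le j\le n+1$. Let $\Lambda$ be a coset of a subgroup of finite index in $\fb^2$. Then, uniformly in $\Lambda$,
\[
\sum_{\nu\in\Lambda}\lambda(\nu\fb^{-2})\,|\nu|^{1/2}\,\Phi(\nu)\ll N^C\,(H/T)^n\,H^n .
\]
\end{lem}

\begin{proof}
Consider the series
\[
f(z)=\sum_{\nu}\lambda(\nu\fb^{-2})\,|\nu|^{1/2}\,e^{2\pi i\tr(\nu z)}\qquad(z\in\HH^n),
\]
summed over the totally positive $\nu\in\fb^2$. Up to a bounded factor it is one of the classical components of $f_\pi$ (see \cite{Shi}). So it is a cusp form of parallel weight two, for a subgroup of level $\fn'$ in one of finitely many Hilbert modular groups. Its Petersson norm is $O(N^C)$.

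This implies the trivial sup-norm bound
\begin{equation}\label{eq:trivial}
y_1\cdots y_n\,|f(z)|\ll N^C .
\end{equation}
Indeed, it suffices to consider the translates of $f$ on the Siegel domains of the full Hilbert modular group. In the part where all $y_i\ll N^2$, a polydisc of radius one covers the quotient $O(N^C)$ times, and the mean value inequality applies. In the remaining part we use the Fourier expansion, whose frequencies are totally positive and have trace $\gg1/N$.

The indicator function of $\Lambda$ is an average of characters $\nu\mapsto e^{2\pi i\tr(\nu x_0)}$ of $\fb^2$, each multiplied by a root of unity. Put $\Theta(u)=\Phi(u)e^{2\pi(u_1+\dots+u_n)/H}$. Integration by parts gives $\widehat\Theta(x)\ll H^n(1+T\|x\|)^{-n-1}$. So the $L^1$-norm of $\widehat\Theta$ is $O((H/T)^n)$. By Fourier inversion,
\[
\sum_{\nu\in\fb^2}\lambda(\nu\fb^{-2})|\nu|^{1/2}\Phi(\nu)e^{2\pi i\tr(\nu x_0)}=\int_{\RR^n}\widehat\Theta(x)\,f\Big(x+x_0+\frac iH(1,\dots,1)\Big)\dif x .
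\]
The lemma now follows from \eqref{eq:trivial}.
\end{proof}

\end{document}
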